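\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Res}{\mathrm{RES}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Dind}{\mathcal{D}_{\mathrm{Ind}}}

\allowdisplaybreaks

\title{On the resolution complexity of random $3$-SAT formulas\\with almost $n^2$ clauses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A basic question about random $3$-SAT is how many clauses a formula on $n$ variables must have before resolution, the proof system behind most complete SAT solvers, can refute it efficiently. It has been known for about twenty-five years that refutations have exponential size when there are $n^{3/2-\varepsilon}$ clauses, and that polynomial size suffices when there are $\Omega(n^2/\log n)$ clauses. Beyond $n^{3/2}$ clauses, the formula has refutations of width $O(\sqrt n)$, and the size--width method gives no information.

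We close this gap up to a polylogarithmic factor. First, with high probability, a random $3$-CNF formula with $n^{2-\varepsilon}$ clauses requires resolution refutations of size $\exp(n^{\varepsilon/8-o(1)})$, and the size remains superpolynomial up to $n^2/\ln^{13}n$ clauses. Second, for clauses of any fixed length $j\ge3$, polynomial-size refutations first appear at $n^{j-1}/(\log n)^{\Theta(1)}$ clauses. Third, the superpolynomial lower bounds need only polylogarithmic independence among the clauses. All three results follow from one deterministic theorem: if every $i\le r$ clauses of a CNF formula contain at least $(1+\eta)i$ variables, then every resolution refutation has size $\exp(\Omega((\eta^4r/\log^2r)^{1/8}))$, regardless of the number of variables.
\end{abstract}

\section{Introduction}
\label{sec:intro}
When a SAT solver reports that a formula is unsatisfiable, its run is a proof of that fact. For backtracking solvers, with or without clause learning, this proof can be written in \emph{resolution}~\cite{BKS04}. A lower bound on the size of resolution refutations is therefore a lower bound on the running time of all such solvers, whatever heuristics they use. Random formulas are the standard test of how these methods behave on typical inputs.

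\paragraph{Random SAT.} A random $3$-CNF formula consists of $m$ clauses over $n$ variables, drawn uniformly and independently. Once $m/n$ exceeds a suitable constant, the formula is unsatisfiable with high probability, and further clauses can only make it easier to refute. Chv\'atal and Szemer\'edi~\cite{CS88} proved that resolution needs exponential size when $m=O(n)$. Beame, Karp, Pitassi, and Saks~\cite{BKPS02} extended the range of exponential lower bounds to $m\le n^{5/4-\varepsilon}$. The size--width relation of Ben-Sasson and Wigderson~\cite{BW01} extended it to $m\le n^{3/2-\varepsilon}$, as worked out in~\cite{B01}. In the other direction, a simple backtracking algorithm finds polynomial-size refutations when $m=\Omega(n^2/\log n)$~\cite{BKPS02}. To our knowledge, neither exponent has been improved since; see~\cite{MT11} for an account of this history.

\paragraph{The dense regime.} Our starting point is the work of Caragiannis, Gravin, and Jiang~\cite{CGJ24} on formulas whose clauses are only $k$-wise independent. They prove that $4$-wise independence forces unsatisfiability with large probability at $O(n^2)$ clauses. They use the two resolution bounds above as benchmarks for what arguments based on a few clauses at a time can achieve. We ask where resolution actually lies between these benchmarks. Three lines of work bear on this question.

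\begin{description}
\item[Refutation by other means.] Spectral algorithms refute random $3$-CNF formulas in polynomial time when $m\ge Cn^{3/2}$ for a large constant $C$~\cite{FGK05,FO07}. At $Cn^{7/5}$ clauses there are polynomial-size witnesses of unsatisfiability~\cite{FKO06}, and even polynomial-size $\mathsf{TC}^0$-Frege refutations~\cite{MT11}, but it is not known how to find them efficiently. Thus, the known exponential lower bounds for resolution end just before the known efficient algorithms begin.

\item[Other measures and proof systems.] Ben-Sasson and Galesi~\cite{BG03} used matchings between clauses and variables to prove lower bounds on clause space, and hence on \emph{tree-like} resolution size, up to $n^{2-\varepsilon}$ clauses. Atserias~\cite{A04} obtained width lower bounds from related game strategies. At these densities, such bounds do not rule out short refutations that reuse derived clauses. For $k$-DNF resolution, which is stronger than resolution, recent lower bounds for random $3$-CNF formulas apply well below $n^{3/2}$ clauses~\cite{C26}.

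\item[Size bounds beyond width.] The weak pigeonhole principle is a well-known case in which the size--width method fails. Its hardness was proved by Raz~\cite{Raz04}, and then by Razborov~\cite{Razborov03} through the pseudo-width method, which de Rezende et al.~\cite{dRNRS25} extended to sparse graphs. That method uses the fact that each pigeon has many holes to choose from, whereas a variable of a random $3$-CNF formula has two values and can be forced by two other variables.
\end{description}

\subsection{Problem formulation}
\label{sec:formulation}
Let $\Res(\phi)$ be the minimum number of clauses in a resolution refutation of $\phi$. We consider random $j$-CNF formulas for a fixed $j\ge3$, with $j=3$ as the main case, and study the following question:
\begin{quote}
How large must $m$ be for $\Res(\phi)$ to be polynomial in $n$ with high probability?
\end{quote}
The natural parameter for this question is
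\begin{equation}\label{eq:Lambda}
\Lambda=\left(\frac{n^{j-1}}{m}\right)^{1/(j-2)},
\end{equation}
which equals $n^2/m$ for $j=3$.

\paragraph{The limits of known methods.} The two existing bounds are best compared in terms of $\Lambda$.
\begin{description}
\item[Upper bound.] When $m/n$ exceeds a large enough constant, the ordered DLL algorithm produces a tree-like refutation of size $2^{O(\Lambda)}n^{O(1)}$ with high probability~\cite{BKPS02}. By~\cite{BW01}, there is then also a refutation whose clauses have width $O(\Lambda+\log n)$.
\item[Lower bound.] If every refutation has width at least $w$, then $\Res(\phi)\ge\exp(\Omega((w-j)^2/n))$~\cite{BW01}. This is trivial once $\Lambda\le\sqrt n$, that is, once $m\ge n^{j/2}$. Random restrictions in the style of~\cite{BP96} meet the same obstacle. One can afford to fix only about $\Lambda$ variables, and so few variables are likely to meet a given clause only if its width is at least about $n/\Lambda$.
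\end{description}
In both methods the loss comes from the total number of variables. We therefore look for a size lower bound that does not involve $n$.

\subsection{Our results}
\label{sec:results}
We show that the upper bound of~\cite{BKPS02} gives the right number of clauses, up to a polylogarithmic factor.

\paragraph{Expanding formulas.} Call a formula $(r,\eta)$-expanding if every $i\le r$ of its clauses contain at least $(1+\eta)i$ variables. Our main result (\textbf{Theorem~\ref{thm:main}}) is that every such formula satisfies
\[
\ln\Res(\phi)=\Omega\left(\left(\frac{\eta^4\,r}{\ln^2(r+1)}\right)^{1/8}\right).
\]
There is no assumption on the number of variables, the number of occurrences of a variable, the lengths of the clauses, or the signs of the literals.

The proof uses a random restriction that is dense enough to satisfy all wide clauses of a given refutation. Such a restriction may falsify many clauses of $\phi$, so we never apply it. Instead, we walk backwards through the refutation with a small partial assignment that is allowed to deviate from the restriction. Each step creates few new deviations. The difficulty is that the walk is long, and the deviations could accumulate. We prevent this by giving each clause of the refutation a random budget of deviations, chosen so that only a few budgets are nearly used up at any time.

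Several ingredients have earlier sources. Satisfying clauses through distinct representatives goes back to~\cite{CS88} in this context, and closure operations on expanders come from~\cite{AR03,ABRW04}. Random thresholds chosen for a given refutation appear in Razborov's filter lemma~\cite{Razborov03,dRNRS25}, where they are attached to pigeons. Our budgets adapt the random shifts used for graph decompositions in~\cite{LS93,MPX13}, combined with Maurey's sampling argument~\cite{P81}.

\paragraph{Random formulas.} For random $j$-CNF formulas we obtain $\ln\Res(\phi)=\Omega(\Lambda^{1/8}/\ln^{3/4}n)$ with probability $1-O(1/\Lambda)$ (see \textbf{Theorem~\ref{thm:random}} for a slightly stronger bound). For $j=3$, the size is $\exp(n^{\Omega(\varepsilon)})$ up to $n^{2-\varepsilon}$ clauses and superpolynomial up to $n^2/\ln^{13}n$ clauses (\textbf{Corollary~\ref{cor:threshold}}). In particular, throughout the range $Cn^{3/2}\le m\le n^{2-\varepsilon}$, the algorithm of~\cite{FO07} refutes a random $3$-CNF formula in polynomial time, while every resolution-based solver needs exponential time. The superpolynomial bound holds for every distribution whose clauses are uniform and $\lceil\ln^{13}n\rceil$-wise independent.

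\subsection{Roadmap}
Section~\ref{sec:prelim} fixes the definitions. Section~\ref{sec:width} is a warm-up on width, which also introduces the partial assignments that we use. We prove the size lower bound for expanding formulas in Section~\ref{sec:size}. In Section~\ref{sec:random} we apply it to random formulas and discuss its tightness.

\section{Preliminaries}
\label{sec:prelim}
A \emph{clause} is a set of literals on distinct variables, read as their disjunction. Its \emph{width} is the number of its literals. A CNF formula $\phi$ is a finite multiset of clauses, and repeated clauses are always counted separately. We write $V(c)$ for the set of variables of a clause $c$, and $V(J)$ for the set of variables of a collection $J$ of clauses. A clause $c$ is \emph{inside} a set $Z$ of variables if $V(c)\subseteq Z$. A partial assignment $\alpha$ has a domain $\dom(\alpha)$. It \emph{falsifies} $c$ if $V(c)\subseteq\dom(\alpha)$ and all literals of $c$ are false under $\alpha$.

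The resolution rule derives $(c_0\setminus\{x\})\cup(c_1\setminus\{\overline x\})$ from two \emph{premises} $c_0\ni x$ and $c_1\ni\overline x$. A \emph{refutation} of $\phi$ is a sequence of clauses that ends with the empty clause, in which each clause belongs to $\phi$ or is derived from two earlier ones. Its \emph{size} is its number of clauses. As is well known, allowing weakening steps or tautological clauses does not decrease the minimum size $\Res(\phi)$. We put $\Res(\phi)=\infty$ when $\phi$ is satisfiable.

\begin{definition}[Expanding formula]
Let $r\ge1$ be an integer and let $0<\eta\le1$. A CNF formula is $(r,\eta)$-expanding if $|V(J)|\ge(1+\eta)|J|$ for every collection $J$ of at most $r$ of its clauses.
\end{definition}

We use the defect form of Hall's theorem: if every set $J$ of left nodes of a bipartite graph has at least $|J|-\nu$ neighbors, then some matching covers all but at most $\nu$ left nodes. We also use the following Chernoff and Bernstein bounds for a binomial random variable $X$ and $h,t>0$. If $\mathbb E X=h$, then $\Pr[X\le h/2]\le e^{-h/8}$. If $\mathbb E X\le h$, then
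\[
\Pr[X\ge2h]\le e^{-h/3}\qquad\text{and}\qquad
\Pr\big[|X-\mathbb E X|\ge t\big]\le2\exp\left(-\frac{t^2}{2(h+t/3)}\right).
\]

\subsection{Random $j$-SAT with full or limited independence}
We denote by $\Dind$ the distribution in which $m$ clauses are drawn independently and uniformly from the $2^j\binom nj$ clauses of width $j$. The following relaxation was introduced in~\cite{CGJ24} for $j=3$.

\begin{definition}[$k$-clause independence]
A distribution on sequences of $m$ clauses of width $j$ over $n$ variables is $k$-clause independent if the clauses in any set of at most $k$ positions are independent and uniform. We write $\cF^j_k(n,m)$ for the family of these distributions.
\end{definition}

Thus $\Dind\in\cF_k^j(n,m)$ for every $k$. An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$.

\section{A lower bound on the width of refutations}
\label{sec:width}
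As a warm-up, we prove a width bound by an argument that is standard (compare~\cite{A04,BG03}). Throughout this section and the next, $\phi$ is $(r,\eta)$-expanding, and
\[
\beta=1+\eta/2,\qquad b=\lceil4/\eta\rceil.
\]

\begin{theorem}\label{thm:width}
Every refutation of $\phi$ contains a clause of width greater than $\frac{r}{2b}-1$.
\end{theorem}

The theorem rests on two lemmas, both of which we need again in Section~\ref{sec:size}. Let $\mu(Z)$ be the number of clauses of $\phi$ inside $Z$. This function is supermodular, that is, $\mu(Y\cup Z)+\mu(Y\cap Z)\ge\mu(Y)+\mu(Z)$. A \emph{solution on $Z$} is an assignment with domain $Z$ that satisfies every clause of $\phi$ inside $Z$.

\begin{definition}[Closed sets and consistent assignments]
A set $A$ of variables is closed if $|A|\le r/2$ and
\begin{equation}\label{eq:closed}
\beta\cdot(\mu(Y)-\mu(A))\le|Y\setminus A|\qquad\text{for all }Y\supseteq A\text{ with }|Y|\le r.
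\end{equation}
A partial assignment is consistent if it extends to a solution on some closed set.
\end{definition}

A restriction of a consistent assignment is consistent, and a consistent assignment falsifies no clause of $\phi$.

\begin{lemma}\label{lem:closure}
Every set $X$ of at most $\frac r{2b}$ variables is contained in a closed set of size at most $b|X|$. In particular, the empty set is closed and the empty assignment is consistent.
\end{lemma}

\begin{proof}
Let $|Z|\le r$. Any $r$ clauses contain more than $r$ variables, so $\mu(Z)<r$. Expansion now gives $\mu(Z)\le|Z|/(1+\eta)$, and hence
\[
\delta(Z):=|Z|-\beta\mu(Z)\ge\frac{\eta}{2(1+\eta)}|Z|\ge\frac{|Z|}{b}.
\]
Let $A$ minimize $\delta$ among the supersets of $X$ of size at most $r$. Minimality gives~\eqref{eq:closed}, and $|A|\le b\delta(A)\le b\delta(X)\le b|X|\le r/2$. For the last statement, take $X=\emptyset$ and note that $\mu(\emptyset)=0$.
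\end{proof}

\begin{lemma}\label{lem:extension}
Let $\alpha$ be consistent, and let $W\supseteq\dom(\alpha)$ have size at most $\frac r{2b}$. Then $\alpha$ extends to a solution on a closed set $B\supseteq W$.
\end{lemma}

\begin{proof}
Extend $\alpha$ to a solution on a closed set $A$, and let $B\supseteq W$ be a closed set given by Lemma~\ref{lem:closure}. Then $|A\cup B|\le r$. Consider the clauses inside $A\cup B$ that are not inside $A$. For every collection $J$ of them, \eqref{eq:closed} with $Y=A\cup V(J)$ gives $|V(J)\setminus A|\ge|J|$. By Hall's theorem, we can choose from each of these clauses a different variable of $B\setminus A$. Set each chosen variable so as to satisfy its clause, and set the rest of $B\setminus A$ arbitrarily. This gives a solution on $A\cup B$, and its restriction to $B$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Suppose that all clauses of a refutation have width at most $\frac r{2b}-1$. The empty clause is falsified by a consistent assignment. Let $c$ be the first clause with this property. It does not belong to $\phi$, so it is derived by resolving on some variable $x$. By Lemma~\ref{lem:extension}, some consistent assignment with domain $V(c)\cup\{x\}$ falsifies $c$. This assignment also falsifies a premise of $c$, contradicting the choice of $c$.
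\end{proof}

\section{A lower bound on the size of refutations}
\label{sec:size}
We now show that the same hypothesis forces refutations to be long.

\begin{theorem}\label{thm:main}
There is an absolute constant $\kappa>0$ such that every $(r,\eta)$-expanding CNF formula $\phi$ satisfies
\[
\ln\Res(\phi)\ge\kappa\left(\frac{\eta^4\,r}{\ln^2(r+1)}\right)^{1/8}.
\]
\end{theorem}

\begin{proof}
Fix a refutation $\Pi$ of $\phi$ of size $S$. Since $\phi$ has no empty clause, $S\ge2$. Define
\begin{align*}
L&=\lceil\log_2S\rceil+2, & K&=\lceil64L^3\ln(r+1)\rceil, & \tau&=2K,\\
s&=\tau L, & q&=\frac1{1000\,b^2s}, & w&=\frac{4s}{q}=4000\,b^2s^2.
\end{align*}
Note that $L\ge3$ and $K\ge40L^3$. We will derive a contradiction from the assumption
\begin{equation}\label{eq:assumption}
8b^2w\le r.
\end{equation}
This suffices. Indeed, $b\le5/\eta$ and $L\le4\log_2S$, so the failure of~\eqref{eq:assumption} gives
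\[
r<8b^2w=128000\,b^4K^2L^2=O\big(\eta^{-4}\ln^8S\cdot\ln^2(r+1)\big),
\]
which is the claimed bound.

For each clause $c$ of $\Pi$ of width at most $w$, use Lemma~\ref{lem:closure} to fix a closed set $A_c\supseteq V(c)$ with $|A_c|\le b|V(c)|\le bw$. Let $\cA$ be the family of these sets. Then $|\cA|\le S\le2^{L-2}$.

We will choose a set $U$ of variables and a \emph{reference assignment} $\sigma\in\{0,1\}^U$. The \emph{deviations} of a partial assignment $\alpha$ are the elements of
\[
D(\alpha)=\{x\in U\cap\dom(\alpha):\alpha(x)\ne\sigma(x)\}.
\]
The proof has four parts. Lemma~\ref{lem:budgets} gives each set in $\cA$ a budget of at most $s$ deviations. Lemma~\ref{lem:repair} extends a consistent assignment while controlling its deviations. Lemmas~\ref{lem:deficiency} and~\ref{lem:reference} choose $U$ and $\sigma$ so that an extension costs at most $K$ deviations, while falsifying a clause of $\Pi$ of width $w$ costs more than $s$. Finally, Lemma~\ref{lem:step} shows that we can always pass from a falsified clause to a falsified premise within the budgets.

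\paragraph{Choosing the budgets.} Given budgets $(\theta_F)_{F\in\cA}$, call a set $D$ of variables \emph{admissible} if $|D\cap F|\le\theta_F$ for all $F\in\cA$. Subsets of admissible sets are admissible. A \emph{list} is a subfamily $Q\subseteq\cA$ with at most $K$ members. We say that $Q$ \emph{guards} $D$ if
\[
|D\cap F|\le\theta_F-\tau\qquad\text{for all }F\in\cA\setminus Q.
\]
In words, $Q$ contains every set whose budget is nearly used up by $D$. The next lemma uses only the number and the sizes of the sets in $\cA$.

\begin{lemma}\label{lem:budgets}
There are budgets $\theta_F\in[\tau,s]$ and a collection $\cL$ of at most $e^{K/8}$ lists, including the empty list, such that every admissible set that is contained in a member of $\cA$ is guarded by a list in $\cL$.
\end{lemma}

\begin{proof}
There are too many sets $D$ for a union bound, so we first approximate them by small samples. A \emph{sample} is a set $R$ of at most $6L^3$ variables that is contained in a member of $\cA$. The number of samples is at most
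\begin{equation}\label{eq:samples}
2^{L-2}(r+1)^{6L^3}\le(r+1)^{7L^3}\le e^{7K/64}.
\end{equation}
Put $p=3L^2/\tau\le1$ and $y_F(R)=|R\cap F|/p$. We claim that, for every set $D$ of size at most $s$ contained in a member of $\cA$, some sample $R$ satisfies
\begin{equation}\label{eq:approx}
\big|\,y_F(R)-|D\cap F|\,\big|\le\tau\qquad\text{for all }F\in\cA.
\end{equation}
To see this, include each element of $D$ in $R$ independently with probability $p$. We have $\mathbb E|R|\le ps=3L^3$, so $\Pr[|R|>6L^3]\le1/2$. For a fixed $F$, Bernstein's inequality with $h=3L^3$ and $t=p\tau=3L^2$ shows that~\eqref{eq:approx} fails with probability at most
\[
2\exp\left(-\frac{9L^4}{6L^3+2L^2}\right)\le2e^{-L}.
\]
Since $2^{L-2}\cdot2e^{-L}<1/2$, the claim follows.

Now let $(\xi_F)_{F\in\cA}$ be independent nonnegative random integers with $\Pr[\xi_F\ge i]=2^{-i}$ for $i=0,1,2,\dots$, and put $\theta_F=\tau(L-\xi_F)$. With probability at least $1-2^{L-2}2^{-L}=3/4$, every $\xi_F$ is at most $L-1$, and then all budgets lie in $[\tau,s]$.

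Fix a sample $R$. Call $F$ \emph{critical} for $R$ if $\theta_F<y_F(R)+2\tau$, and \emph{overdrawn} for $R$ if $\theta_F<y_F(R)-\tau$. With $z=L-2-y_F(R)/\tau$, these are the events $\xi_F>z$ and $\xi_F>z+3$. For every real $z$ we have $\Pr[\xi_F>z+3]\ge\frac18\Pr[\xi_F>z]$. Hence, conditioned on which sets are critical, each critical set is overdrawn independently with probability at least $1/8$. Therefore
\[
\Pr[\text{more than $K$ sets are critical for $R$ and none is overdrawn}]\le(7/8)^K\le e^{-K/8}.
\]
By~\eqref{eq:samples}, this happens for some sample with probability at most $e^{-K/64}<1/2$. We can thus fix budgets in $[\tau,s]$ for which it happens for no sample.

Let $Q(R)$ be the family of sets that are critical for $R$. Let $\cL$ consist of the empty list and of the families $Q(R)$ for all samples $R$ with no overdrawn set. Each of these families has at most $K$ members, and $|\cL|\le e^{7K/64}+1\le e^{K/8}$.

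Finally, let $D\subseteq A\in\cA$ be admissible. Then $|D|\le\theta_A\le s$, so some sample $R$ satisfies~\eqref{eq:approx}. For every $F$ we have $y_F(R)-\tau\le|D\cap F|\le\theta_F$, so no set is overdrawn and $Q(R)\in\cL$. If $F\notin Q(R)$, then $\theta_F\ge y_F(R)+2\tau\ge|D\cap F|+\tau$. Thus $Q(R)$ guards $D$.
\end{proof}

We fix these budgets and the collection $\cL$ from now on. They do not depend on $U$ or $\sigma$.

\paragraph{Extending an assignment with few deviations.} For a closed set $A$ and a set $T$ of variables, define the \emph{deficiency}
\begin{equation}\label{eq:deficiency}
\nu_A(T)=\max\big\{\mu(Y)-\mu(A)-|Y\setminus(A\cup T)|\ :\ Y\supseteq A,\ |Y|\le r\big\}.
\end{equation}
It measures by how much Hall's condition fails when the variables of $A\cup T$ may not be used. It is a nonnegative integer, is nondecreasing in $T$, and depends only on $T\setminus A$. The following lemma holds for any $U$ and $\sigma$.

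\begin{lemma}\label{lem:repair}
Let $\alpha$ be consistent, let $A$ be closed, and suppose that $A\subseteq\dom(\alpha)\subseteq W$ and $|W|\le\frac r{2b}$. Then there is a consistent assignment $\alpha'$ with domain $W$ such that
\begin{enumerate}
\item[(i)] $\alpha'$ agrees with $\alpha$ on $A$;
\item[(ii)] $D(\alpha')\cap\dom(\alpha)\subseteq D(\alpha)$;
\item[(iii)] $|D(\alpha')\setminus A|\le\nu_A(U\cap W)$.
\end{enumerate}
\end{lemma}

Note that $\alpha'$ may change values of $\alpha$ outside $A$. By (ii), such changes never create a deviation.

\begin{proof}
By Lemma~\ref{lem:extension}, $\alpha$ extends to a solution $\gamma$ on a closed set $B\supseteq W$. Put $T=(U\cap W)\setminus A$ and $\nu=\nu_A(T)$. Let $J$ be the collection of clauses of $\phi$ inside $B$ but not inside $A$. For $J'\subseteq J$, taking $Y=A\cup V(J')$ in~\eqref{eq:deficiency} gives
\[
|V(J')\setminus(A\cup T)|\ge\mu(Y)-\mu(A)-\nu\ge|J'|-\nu.
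\]
By the defect form of Hall's theorem, all but at most $\nu$ clauses of $J$ can be matched to distinct variables of $B\setminus(A\cup T)$, each clause to one of its own variables.

For each $c\in J$, fix a \emph{witness}, that is, a variable whose literal in $c$ is true under $\gamma$. From each unmatched clause of $J$ we follow a path of variables. The path starts at the witness of that clause. If the current variable is matched to a clause, the path moves to the witness of that clause. It stops on reaching an unmatched variable or a variable that it has already visited. Let $H$ be the set of variables on these paths. Each path contains at most one unmatched variable, and all variables of $T$ are unmatched. Hence $|H\cap T|\le\nu$.

Define $\gamma'$ on $B$ as follows. A matched variable outside $H$ is set so as to satisfy its clause. A variable $x\in T\setminus H$ gets the value $\sigma(x)$. All other variables, and in particular those of $A\cup H$, keep their values under $\gamma$.

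The clauses inside $A$ remain satisfied. If a clause of $J$ is unmatched, or is matched to a variable of $H$, then its witness lies in $H$ and still satisfies it. Every other clause of $J$ is satisfied by its matched variable. So $\gamma'$ is a solution on $B$, and its restriction $\alpha'$ to $W$ is consistent and satisfies (i). We have $D(\alpha')\setminus A\subseteq H\cap T$, which gives (iii). Also, $\alpha'$ agrees with $\gamma$ on $D(\alpha')\subseteq A\cup H$, and $\gamma$ extends $\alpha$, which gives (ii).
\end{proof}

\paragraph{Choosing the reference assignment.} Include each variable in $U$ independently with probability $q$, and choose $\sigma\in\{0,1\}^U$ uniformly at random. Put $u=24Kbs$, so that $u\le bw$. We first show that a sparse random set is very unlikely to have a large deficiency.

\begin{lemma}\label{lem:deficiency}
For every fixed $A\in\cA$ and every fixed set $P$ of variables,
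\[
\Pr\big[\,|U\cap P|\le u\ \text{ and }\ \nu_A(U\cap P)\ge K\,\big]\le e^{-2K}.
\]
\end{lemma}

\begin{proof}
For $Y\supseteq A$ with $|Y|\le r$, put $g(Y)=\mu(Y)-\mu(A)-|Y\setminus A|$. By~\eqref{eq:closed},
\begin{equation}\label{eq:g}
g(Y)\le-\left(1-\frac1\beta\right)|Y\setminus A|\le-\frac{|Y\setminus A|}{b}.
\end{equation}
Let $T$ be disjoint from $A$, with $|T|\le u$. Then $\nu_A(T)$ is the maximum of $g(Y)+|Y\cap T|$. Call the maximizers \emph{$T$-optimal}. The maximum is nonnegative, so~\eqref{eq:g} shows that every $T$-optimal set has $|Y\setminus A|\le bu$. The union of two $T$-optimal sets therefore has size at most $|A|+2bu\le3b^2w\le r$. Since $g(Y)+|Y\cap T|$ is supermodular in $Y$, the union and the intersection of two $T$-optimal sets are $T$-optimal. Hence there are a smallest $T$-optimal set $Y^-(T)$ and a largest one $Y^+(T)$.

Suppose that $\nu_A(T)\ge1$. Since $g\le0$, the set $Y^-(T)$ contains some $x\in T$. This variable lies in every $T$-optimal set, so integrality gives $\nu_A(T\setminus\{x\})=\nu_A(T)-1$. If $\nu_A(T)\ge K$, we can repeat this $K$ times and obtain $E\subseteq T$ with $|E|=K$ and $\nu_A(T\setminus E)=\nu_A(T)-K$. Write $T'=T\setminus E$. For any $T$-optimal set $Y$,
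\[
\nu_A(T)=g(Y)+|Y\cap T'|+|Y\cap E|\le\nu_A(T')+K=\nu_A(T).
\]
Equality forces $Y$ to be $T'$-optimal and to contain $E$. Thus $E\subseteq Y^+(T')\setminus A$. This last set has at most $bu$ elements and depends only on $T'$.

Now consider the random set $\mathbf T=(U\cap P)\setminus A$. For disjoint $T',E\subseteq P\setminus A$ with $|E|=K$, we have
\[
\Pr[\mathbf T=T'\cup E]=\left(\frac q{1-q}\right)^K\Pr[\mathbf T=T']\le(2q)^K\Pr[\mathbf T=T'].
\]
Sum over all $T'$ of size at most $u$ and over the at most $\binom{bu}{K}$ choices of $E$ for each $T'$. The probability in the statement is at most
\[
\binom{bu}{K}(2q)^K\le\left(\frac{2e\,buq}{K}\right)^K=\left(\frac{48e}{1000}\right)^K\le e^{-2K}.\qedhere
\]
\end{proof}

A \emph{region} is a set of the form
\[
P=A_1\cup A_2\cup A_3\cup\bigcup_{F\in Q\cup Q'}F,
\]
where $A_1,A_2,A_3\in\cA$ and $Q,Q'\in\cL$, with repetitions allowed.

\begin{lemma}\label{lem:reference}
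There are $U$ and $\sigma$ with the following properties.
\begin{enumerate}
\item[(R1)] Every clause of $\Pi$ of width exactly $w$ has more than $s$ literals that are true under $\sigma$.
\item[(R2)] For every region $P$ and every $A\in\cA$, we have $|U\cap P|\le u$ and $\nu_A(U\cap P)\le K$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a clause of width $w$, the number of literals made true by $\sigma$ is binomial with mean $qw/2=2s$. So (R1) fails with probability at most $Se^{-s/4}<1/2$.

A region is a union of at most $2K+3\le3K$ members of $\cA$. Hence $\mathbb E|U\cap P|\le3Kbwq=u/2$, and $\Pr[|U\cap P|>u]\le e^{-u/6}\le e^{-2K}$. The number of pairs $(P,A)$ is at most $|\cA|^4|\cL|^2\le2^{4L}e^{K/4}\le e^K$. Together with Lemma~\ref{lem:deficiency}, this shows that (R2) fails with probability at most $2e^{-K}<1/2$.
\end{proof}

\paragraph{Walking through the refutation.} Fix $U$ and $\sigma$ as in Lemma~\ref{lem:reference}. For a list $Q$, write $U(Q)=U\cap\bigcup_{F\in Q}F$. Call a clause $c$ of $\Pi$ \emph{good} if its width is less than $w$ and there are a list $Q\in\cL$ and a consistent assignment $\alpha$ with domain $A_c\cup U(Q)$ such that
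\begin{enumerate}
\item[(G1)] $\alpha$ falsifies $c$;
\item[(G2)] $D(\alpha)$ is admissible;
\item[(G3)] $Q$ guards $D(\alpha)\cap A_c$.
\end{enumerate}
The variables of $U(Q)$ are assigned in advance so that the sets in $Q$ receive no further deviations in the next step. Every other set has room for $\tau=2K$ more.

\begin{lemma}\label{lem:step}
Every good clause is derived by the resolution rule and has a good premise.
\end{lemma}

\begin{proof}
Let $c$ be good, with list $Q$ and assignment $\alpha$, and put $D_0=D(\alpha)\cap A_c$. Since $\alpha$ is consistent and falsifies $c$, the clause $c$ does not belong to $\phi$. So it is derived from two earlier clauses $c_0$ and $c_1$ by resolving on a variable $x$. Each premise has at most one literal outside $c$, and therefore has width at most $w$. In particular, $A_{c_0}$ and $A_{c_1}$ are defined.

We will apply Lemma~\ref{lem:repair} twice, each time with a domain of the form
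\[
W(Q')=A_c\cup A_{c_0}\cup A_{c_1}\cup U(Q)\cup U(Q'),\qquad Q'\in\cL.
\]
Such a set is contained in a region. By (R2) and~\eqref{eq:assumption}, it satisfies
\[
|W(Q')|\le3bw+u\le4bw\le\frac r{2b}\qquad\text{and}\qquad\nu_A(U\cap W(Q'))\le K\quad\text{for all }A\in\cA.
\]

\emph{Step 1: choosing the premise.} Apply Lemma~\ref{lem:repair} to $\alpha$, with the closed set $A_c$ and the domain $W(\emptyset)$, and call the result $\alpha_1$. If $F\in Q$, then $U\cap F\subseteq\dom(\alpha)$, so (ii) and (G2) give
\begin{equation}\label{eq:guarded}
|D(\alpha_1)\cap F|\le|D(\alpha)\cap F|\le\theta_F.
\end{equation}
If $F\in\cA\setminus Q$, then (i), (iii), and (G3) give
\begin{equation}\label{eq:unguarded}
|D(\alpha_1)\cap F|\le|D_0\cap F|+K\le\theta_F-K.
\end{equation}
Thus $D(\alpha_1)$ is admissible.

The assignment $\alpha_1$ agrees with $\alpha$ on $V(c)$ and gives a value to $x$. So it falsifies a premise $c'\in\{c_0,c_1\}$. Every literal of $c'$ that is true under $\sigma$ contributes a variable to $D(\alpha_1)\cap A_{c'}$. This set has size at most $\theta_{A_{c'}}\le s$. By (R1), the width of $c'$ is not $w$, and so it is less than $w$.

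\emph{Step 2: changing the list.} The set $D_1=D(\alpha_1)\cap A_{c'}$ is admissible and is contained in a member of $\cA$. By Lemma~\ref{lem:budgets}, some $Q'\in\cL$ guards it. Apply Lemma~\ref{lem:repair} to $\alpha_1$, with the closed set $A_{c'}$ and the domain $W(Q')$, and call the result $\alpha_2$. We check that $D(\alpha_2)$ is admissible, again using the old list $Q$. If $F\in Q$, then $U\cap F\subseteq\dom(\alpha_1)$, so (ii) and~\eqref{eq:guarded} give $|D(\alpha_2)\cap F|\le\theta_F$. If $F\in\cA\setminus Q$, then (i), (iii), and~\eqref{eq:unguarded} give
\[
|D(\alpha_2)\cap F|\le|D_1\cap F|+K\le|D(\alpha_1)\cap F|+K\le\theta_F.
\]

Let $\alpha'$ be the restriction of $\alpha_2$ to $A_{c'}\cup U(Q')$. It is consistent, and $D(\alpha')\subseteq D(\alpha_2)$ is admissible. It agrees with $\alpha_1$ on $A_{c'}$. Hence it falsifies $c'$, and $D(\alpha')\cap A_{c'}=D_1$ is guarded by $Q'$. So $c'$ is good.
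\end{proof}

\paragraph{Putting everything together.} The last clause of $\Pi$ is empty, and so is its closed set. It is good: take the empty assignment and the empty list, which guards the empty set because every budget is at least $\tau$. Therefore $\Pi$ has a first good clause. By Lemma~\ref{lem:step}, an earlier clause is good as well. This contradiction shows that~\eqref{eq:assumption} is false, and Theorem~\ref{thm:main} follows.
\end{proof}

\section{Bounds for random formulas}
\label{sec:random}
It remains to check that random formulas expand. The usual first-moment calculation involves only $r$ clauses at a time, so it also applies under limited independence.

\begin{theorem}\label{thm:random}
Fix $j\ge3$. Let $j\le n\le m\le n^{j-1}$ and $k\ge1$, let $\Lambda$ be as in~\eqref{eq:Lambda}, and put $\lambda=\min\{k,\Lambda\}$. For every $\cD\in\cF_k^j(n,m)$, a formula $\phi\sim\cD$ satisfies
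\[
\ln\Res(\phi)=\Omega\left(\frac{\lambda^{1/8}}{\ln^{1/2}n\cdot\ln^{1/4}(\lambda+1)}\right)
\]
with probability $1-O(1/\Lambda)$, where the implied constants depend only on $j$. For $\cD=\Dind$, this holds with $\lambda=\Lambda$.
\end{theorem}

\begin{proof}
Put $a=2^je^4$. We show that the bound fails with probability at most $4a/\Lambda$, so we may assume that $\Lambda\ge4a$. Let
\[
\eta=\frac1{\ln n},\qquad r=\min\left\{k,\left\lfloor\frac{\Lambda}{2a}\right\rfloor\right\}.
\]
Then $\eta\le1$ and $\lambda/(4a)\le r\le\lambda$. Since $m\ge n$, we also have $\Lambda\le n$ and hence $2r\le n$.

If $\phi$ is not $(r,\eta)$-expanding, then for some $1\le i\le r$ there are $i$ clauses inside a set of $v=\lfloor(1+\eta)i\rfloor$ variables, where $i\le v\le2i$. Any $i$ clauses are independent, and each lies inside a given such set with probability at most $(v/n)^j$. For a fixed $i$, the probability of this event is therefore at most
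\begin{align*}
\binom mi\binom nv\left(\frac vn\right)^{ji}
&\le\left[\frac{em}{i}\left(\frac{en}{i}\right)^{1+\eta}\left(\frac{2i}{n}\right)^j\right]^i\\
&\le\left[2^je^3n^{\eta}\left(\frac i\Lambda\right)^{j-2}\right]^i\le\left(\frac{ai}{\Lambda}\right)^i.
\end{align*}
The last inequality uses $n^\eta=e$ and $i\le\Lambda$. As $ai/\Lambda\le1/2$, the sum over $i$ is at most $\frac a\Lambda\sum_{i\ge1}i\,2^{1-i}=4a/\Lambda$. When $\phi$ is $(r,\eta)$-expanding, Theorem~\ref{thm:main} gives the stated bound.
\end{proof}

Expansion depends only on the variables of the clauses. The theorem thus remains true if an adversary chooses all signs after seeing these variables.

\begin{corollary}\label{cor:threshold}
Fix $j\ge3$ and $\varepsilon>0$, let $m\ge n$, and let $\phi\sim\Dind$. The following hold with high probability.
\begin{enumerate}
\item If $m\le n^{j-1-\varepsilon}$, then $\Res(\phi)\ge\exp\big(n^{\varepsilon/(8(j-2))-o(1)}\big)$.
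\item If $m\le n^{j-1}/(\ln n)^{13(j-2)}$, then $\Res(\phi)\ge\exp\big((\ln n)^{9/8-o(1)}\big)=n^{\omega(1)}$.
\end{enumerate}
The same conclusions hold for every distribution in $\cF_k^j(n,m)$, provided that $k\ge n^{\varepsilon/(j-2)}$ in the first case and $k\ge\ln^{13}n$ in the second.
\end{corollary}

\begin{proof}
We have $\lambda\ge n^{\varepsilon/(j-2)}$ in the first case and $\lambda\ge\ln^{13}n$ in the second. In both cases $\Lambda\ge\lambda\to\infty$, and Theorem~\ref{thm:random} gives $\ln\Res(\phi)\ge\lambda^{1/8-o(1)}/\ln^{1/2}n$ with high probability.
\end{proof}

\subsection{On the tightness of the bounds}
For $\phi\sim\Dind$, the upper bound $\Res(\phi)\le2^{O(\Lambda)}n^{O(1)}$ of~\cite{BKPS02} is polynomial when $m=\Omega(n^{j-1}/\log^{j-2}n)$. Corollary~\ref{cor:threshold} therefore determines the number of clauses at which polynomial-size refutations appear, up to a polylogarithmic factor. For $3$-SAT, this number lies between $n^2/\ln^{13}n$ and $O(n^2/\log n)$.

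We do not determine the exact size below this point. For a random $3$-CNF formula with $n^{2-\varepsilon}$ clauses and fixed $0<\varepsilon<1$, the two bounds give
\[
n^{\varepsilon/8-o(1)}\le\ln\Res(\phi)\le O(n^{\varepsilon})
\]
with high probability. For $\varepsilon$ close to $1$, the size--width method gives a better lower bound than ours. Our exponent $1/8$ comes from the requirement that $r$ be at least of order $b^4K^2L^2$, where Lemma~\ref{lem:budgets} needs $K$ of order $L^3\ln r$. It remains open whether $\ln\Res(\phi)=n^{\varepsilon-o(1)}$, and whether Theorem~\ref{thm:main} extends to polynomial calculus or to $2$-DNF resolution.

\begin{thebibliography}{99}

\bibitem{ABRW04}
Michael Alekhnovich, Eli Ben-Sasson, Alexander~A. Razborov, and Avi Wigderson.
\newblock Pseudorandom generators in propositional proof complexity.
\newblock {\em SIAM Journal on Computing}, 34(1):67--88, 2004.

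\bibitem{AR03}
Michael Alekhnovich and Alexander~A. Razborov.
\newblock Lower bounds for polynomial calculus: Non-binomial case.
\newblock {\em Proceedings of the Steklov Institute of Mathematics}, 242:18--35, 2003.

\bibitem{A04}
Albert Atserias.
\newblock On sufficient conditions for unsatisfiability of random formulas.
\newblock {\em Journal of the ACM}, 51(2):281--311, 2004.

\bibitem{BKPS02}
Paul Beame, Richard Karp, Toniann Pitassi, and Michael Saks.
\newblock The efficiency of resolution and Davis--Putnam procedures.
\newblock {\em SIAM Journal on Computing}, 31(4):1048--1075, 2002.

\bibitem{BKS04}
Paul Beame, Henry Kautz, and Ashish Sabharwal.
\newblock Towards understanding and harnessing the potential of clause learning.
\newblock {\em Journal of Artificial Intelligence Research}, 22:319--351, 2004.

\bibitem{BP96}
Paul Beame and Toniann Pitassi.
\newblock Simplified and improved resolution lower bounds.
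\newblock In {\em Proceedings of the 37th Annual Symposium on Foundations of Computer Science (FOCS)}, pages 274--282, 1996.

\bibitem{B01}
Eli Ben-Sasson.
\newblock {\em Expansion in Proof Complexity}.
\newblock PhD thesis, Hebrew University of Jerusalem, 2001.

\bibitem{BG03}
Eli Ben-Sasson and Nicola Galesi.
\newblock Space complexity of random formulae in resolution.
\newblock {\em Random Structures and Algorithms}, 23(1):92--109, 2003.

\bibitem{BW01}
Eli Ben-Sasson and Avi Wigderson.
\newblock Short proofs are narrow---resolution made simple.
\newblock {\em Journal of the ACM}, 48(2):149--169, 2001.

\bibitem{CGJ24}
Ioannis Caragiannis, Nick Gravin, and Zhile Jiang.
\newblock On the satisfiability of random $3$-SAT formulas with $k$-wise independent clauses.
\newblock arXiv:2411.03813, 2024.

\bibitem{C26}
Gaia Carenini.
\newblock Random 3-CNF formulas are hard for $k$-DNF resolution up to $k=O(\sqrt{\log n})$.
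\newblock {\em Electronic Colloquium on Computational Complexity}, TR26-158, 2026.

\bibitem{CS88}
Va\v{s}ek Chv\'atal and Endre Szemer\'edi.
\newblock Many hard examples for resolution.
\newblock {\em Journal of the ACM}, 35(4):759--768, 1988.

\bibitem{dRNRS25}
Susanna~F. de~Rezende, Jakob Nordstr\"om, Kilian Risse, and Dmitry Sokolov.
\newblock Exponential resolution lower bounds for weak pigeonhole principle and perfect matching formulas over sparse graphs.
\newblock {\em TheoretiCS}, Article 9, 2025. arXiv:1912.00534.

\bibitem{FKO06}
Uriel Feige, Jeong~Han Kim, and Eran Ofek.
\newblock Witnesses for non-satisfiability of dense random 3CNF formulas.
\newblock In {\em Proceedings of the 47th Annual Symposium on Foundations of Computer Science (FOCS)}, pages 497--508, 2006.

\bibitem{FO07}
Uriel Feige and Eran Ofek.
\newblock Easily refutable subformulas of large random 3CNF formulas.
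\newblock {\em Theory of Computing}, 3(1):25--43, 2007.

\bibitem{FGK05}
Joel Friedman, Andreas Goerdt, and Michael Krivelevich.
\newblock Recognizing more unsatisfiable random $k$-SAT instances efficiently.
\newblock {\em SIAM Journal on Computing}, 35(2):408--430, 2005.

\bibitem{LS93}
Nathan Linial and Michael Saks.
\newblock Low diameter graph decompositions.
\newblock {\em Combinatorica}, 13(4):441--454, 1993.

\bibitem{MPX13}
Gary~L. Miller, Richard Peng, and Shen~Chen Xu.
\newblock Parallel graph decompositions using random shifts.
\newblock In {\em Proceedings of the 25th ACM Symposium on Parallelism in Algorithms and Architectures (SPAA)}, pages 196--203, 2013.

\bibitem{MT11}
Sebastian M\"uller and Iddo Tzameret.
\newblock Short propositional refutations for dense random 3CNF formulas.
\newblock arXiv:1101.3970, 2011.

\bibitem{P81}
Gilles Pisier.
\newblock Remarques sur un r\'esultat non publi\'e de B.~Maurey.
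\newblock In {\em S\'eminaire d'Analyse Fonctionnelle 1980--1981}, expos\'e 5. \'Ecole Polytechnique, 1981.

\bibitem{Raz04}
Ran Raz.
\newblock Resolution lower bounds for the weak pigeonhole principle.
\newblock {\em Journal of the ACM}, 51(2):115--138, 2004.

\bibitem{Razborov03}
Alexander~A. Razborov.
\newblock Resolution lower bounds for the weak functional pigeonhole principle.
\newblock {\em Theoretical Computer Science}, 303(1):233--243, 2003.

\end{thebibliography}

\end{document}
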